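\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Terminology}[thm]{Terminology}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}{\,\lrcorner\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{The Fubini--Study cone and the regularity of the singular set of a $G_2$- or $Spin(7)$-instanton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a stationary $SO(3)$-instanton in dimension $7$ or $8$ has the Fubini--Study cylinder as one tangent cone at a point. We prove that its singular set near that point is a smooth submanifold of codimension $6$, along which the instanton is conical at a polynomial rate. Nothing is assumed about the shape of the singular set. Consequently, wherever the energy density of such a $G_2$-instanton is less than that of one bubble, its singular set is a locally finite graph with smooth edges and even valences. In a limit without bubbling, the edges come from singular curves of the approximating instantons, and these curves converge smoothly.
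\end{abstract}

\section{Introduction}

Donaldson--Thomas \cite{DT} and Donaldson--Segal \cite{DS} proposed invariants of manifolds of dimension $7$ and $8$ built from the solutions of
\begin{equation}\label{instanton}
F_A\wedge\psi=0\quad(G_2),\qquad\qquad \star F_A=-\Phi\wedge F_A\quad(Spin(7)).
\end{equation}
By Tian \cite{T}, a sequence of solutions may bubble along a calibrated set, and its limit may have non-removable singularities. These are expected to have codimension at least $6$. In dimension $7$ one therefore expects singular curves.

Y.~Wang \cite{W1} studied the linearized equation of a $G_2$-instanton that is conical along a circle. He showed that his scheme for deforming the circle leaves an infinite dimensional obstruction, unless the rank is $2$ and the cone comes from the Fubini--Study connection on $T\PP^2$. Gutwein--Wang \cite{GW} found that the same cone is the only one with non-negative virtual dimension on a $6$-manifold. Both theories start from an ansatz: the singular set is a submanifold, and the connection is asymptotic to a given cone along it. Compactness arguments give much less, namely a closed singular set and tangent cones along subsequences. We show that, for the cone singled out by Wang, the ansatz holds automatically.

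The structure group is $SO(3)$, which covers $SU(2)$-instantons and projective $U(2)$-instantons. The $G_2$- or $Spin(7)$-structure is smooth and may have torsion. A \emph{singular instanton} is a finite energy solution of \eqref{instanton} off a closed set $S$ of points of energy concentration, whose Chern--Weil current is closed (Definition \ref{def singular}). Its energy density $\Theta$ is normalized so that a bubble of charge one has density $1$. The \emph{Fubini--Study cylinder} is the pullback of the projective Fubini--Study connection to $\R^{n-6}\times(\C^3\setminus O)$. It has density $3/4$. A point at which some tangent cone is such a cylinder is an \emph{FS point}.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $x$ be an FS point of a singular instanton $A$ in dimension $n\in\{7,8\}$. The following hold in a neighborhood of $x$.
\begin{enumerate}
\item The singular set $S$ is a smooth embedded submanifold of dimension $n-6$.
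\item At each $y\in S$ the tangent cone is unique. It is the Fubini--Study cylinder with axis $T_yS$.
\item Let $r$ be the distance to $S$ and $T$ a smooth vector field tangent to $S$. For a universal $\alpha>0$,
\[
|F_A|=O(r^{-2}),\qquad |\partial_r\ip F_A|+|T\ip F_A|=O(r^{-2+\alpha}).
\]
On each normal disc there is a gauge in which $A$ differs from the Fubini--Study cone by a form $a$ with $|\nabla^m a|=O(r^{-1+\alpha-m})$ for all $m$.
\end{enumerate}}

Below the density of a bubble, no hypothesis on tangent cones is needed.

\medskip
\noindent\textbf{Theorem B.} \emph{Let $A$ be a singular instanton and let $U$ be the open set $\{\Theta<1\}$.
\begin{enumerate}
\item If $n=7$, then $S\cap U$ is a locally finite graph. Each $x\in S\cap U$ has a neighborhood in which $S\setminus\{x\}$ is a disjoint union of an even number (possibly zero) of smooth arcs. These arcs have finite length, end at $x$, and consist of FS points.
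\item If $n=8$, then $S\cap U$ is the union of a smooth embedded surface of FS points and a relatively closed set of Hausdorff dimension at most $1$.
\end{enumerate}}

\noindent\textbf{Theorem C.} \emph{Suppose singular instantons $A_i$ converge to $A$ without loss of energy, and the underlying structures converge smoothly. Near each FS point of $A$, the singular set of $A_i$ is, for large $i$, a graph over $S$ consisting of FS points. These graphs converge smoothly to $S$.}

\medskip
\noindent\textbf{Corollary D.} \emph{An Uhlenbeck limit of smooth $SO(3)$-instantons has no FS point outside the support of the defect measure. If $n=7$, a point of the blow-up set at which the limit energy measure has density less than $1$ is isolated in that set.}

\medskip
Thus an instanton close in the weak topology to one with Fubini--Study curves is itself conical along nearby smooth curves, provided no energy is lost. The curves cannot end, break into points, or branch in such a perturbation. FS points occur, for example, on products of a circle with a Calabi--Yau $3$-fold carrying a suitable reflexive sheaf \cite{BS,JSW}. Their use in twisted connected sums was proposed in \cite{JW}.

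For stationary connections, the strata of the singular set are rectifiable by Yu Wang \cite{YW}. Uniqueness of tangent cones is known at isolated singularities under additional hypotheses \cite{Y,CP}, and for Hermitian Yang--Mills connections on K\"ahler manifolds \cite{JSW,CS}, where the singular set is a subvariety. We know of no earlier smoothness theorem for a positive dimensional singular set of a general $G_2$- or $Spin(7)$-instanton.

Our models are the theorems of Taylor \cite{Ta} and Simon \cite{S1} on minimal surfaces, and of Hardt--Lin \cite{HL} on harmonic maps. The use of topology to exclude gaps in a singular set appears in these works and in Colombo--Edelen--Spolaor \cite{CES}. For minimal submanifolds, higher regularity of $C^{1,\alpha}$ singular strata is treated in \cite{HR}. The infinite dimensional obstruction to deforming such strata is analyzed by Mazzeo--Parker \cite{MP}.

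The proof of Theorem A combines three facts.
\begin{enumerate}
\item The Fubini--Study bundle on $\Sp^5$ is the generator of $\pi_4(SO(3))=\Z/2$, and no other cylinder over a cone on $\C^3$ has density in $(0,1)$. Hence the instanton is close to a cylinder at every nearby singular point and every small scale (Proposition \ref{all scales}).
\item On the cylinder, the only Jacobi fields of moderate growth are the Atiyah classes $c\ip F$, with $c$ a constant vector (Proposition \ref{liouville}). The spectral input is the vanishing of Wang's essential obstruction.
\item Along the unknown singular set, every Jacobi field of size about $r^{-2}$ is therefore asymptotic to $c\ip F$ with $c$ H\"older continuous (Proposition \ref{expansion}). The contraction of $F$ with a coordinate vector is such a field, up to a lower order error, and its coefficient gives the slope of $S$.
\end{enumerate}
The third fact plays the role of the boundary Harnack inequality in free boundary problems \cite{AC,DSa}. We prove it by blow-up, in the spirit of \cite{S2}. All the quantities involved are gauge covariant, so no gauge has to be fixed near $S$.

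Rank two is essential to our argument, since $\pi_4(SU(k))=0$ for $k\geq3$. We do not prove uniqueness of the tangent cone at the vertices in Theorem B.

Organization of the paper: Section \ref{sec prelim} gives the definitions and classifies the cylinders of small density. Sections \ref{sec linear}, \ref{sec gaps} and \ref{sec expansion} prove the second, first and third facts. Section \ref{sec smooth} proves smoothness and Section \ref{sec proofs} deduces the main results. Routine material is in the Appendix.

\section{Preliminary}\label{sec prelim}

\subsection{Singular instantons}

A $G_2$-instanton on $M^7$ pulls back to a $Spin(7)$-instanton on $M\times\R$ with $\Phi=dt\wedge\phi+\psi$. All notions below are compatible with this pullback, so we take $n=8$ until Section \ref{sec proofs}. We write $\Phi_0$ for the standard structure on $\R^8$, $F$ for the curvature, and $\g$ for the adjoint bundle. We identify $\mathfrak{so}(3)$ with $\mathfrak{su}(2)$ and put $|\xi|^2=-\tr\xi^2$. Every connection satisfies
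\begin{equation}\label{calibration}
|F|^2\vol-\Phi\wedge\tr(F\wedge F)=4|\pi_7F|^2\vol,
\end{equation}
and the instanton equation is $\pi_7F=0$, that is, $F\in\Lambda^2_{21}=\mathfrak{spin}(7)$. The \emph{energy measure} is $|F|^2\vol$. With $\omega_k$ the volume of the unit $k$-ball, set
\[
\theta(x,\rho)=\frac{1}{8\pi^2\omega_{n-4}\rho^{n-4}}\int_{B_\rho(x)}|F|^2,\qquad \Theta(x)=\lim_{\rho\to0}\theta(x,\rho).
\]
We use the same notation for limits of energy measures.

We need the $\epsilon$-regularity theorem for \emph{smooth} instantons (\cite{N}, and \cite[\S2]{CW} in the presence of torsion). There is $\epsilon_0>0$ such that, on a sufficiently small ball, $\theta(x,\rho)\leq\epsilon_0$ implies $|\nabla^mF|\leq C_m\rho^{-2-m}$ on $B_{\rho/8}(x)$. Fix any such $\epsilon_0<1/2$.

\begin{Def}\label{def singular}
A \emph{singular instanton} on $M$ is a smooth instanton $A$ on an $SO(3)$-bundle over $M\setminus S$, where $S$ is a closed null set, such that
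\begin{enumerate}
\item[(i)] $F\in L^2_{loc}(M)$;
\item[(ii)] $\tr(F\wedge F)$ is a closed current on $M$;
\item[(iii)] $\Theta\geq\epsilon_0$ on $S$.
\end{enumerate}
\end{Def}

Conditions (i) and (ii) imply stationarity, up to a torsion term. They also imply the monotonicity formula \eqref{monotone}, so $\Theta$ exists and is upper semicontinuous. By (i) and (iii), $\mathcal H^{n-4}(S)=0$.

\begin{rmk}
Condition (iii) says that removable singularities have been removed. An admissible instanton in the sense of \cite{T} which satisfies (ii) can be arranged to satisfy (iii), for $\epsilon_0$ small, by the theorem of Tao--Tian \cite{TT} (see \cite{CW} for torsion). For a limit of smooth instantons, (ii) says that the bubbling current has no boundary; compare \cite[\S4.2]{T}. We keep (ii) as a hypothesis. Corollary D does not need it.
\end{rmk}

The following is standard; it comes from the chain $Spin(7)\supset G_2\supset SU(3)\supset SU(2)$ of stabilizers.

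\begin{fact}\label{algebra}
$Spin(7)$ is transitive on $2$-planes. The elements of $\mathfrak{spin}(7)$ annihilating a $2$-plane $V$ are the primitive $(1,1)$-forms on $V^\perp\cong\C^3$. A non-zero element annihilating a $3$-plane has as its kernel the unique Cayley $4$-plane containing that $3$-plane.
\end{fact}

\subsection{Limits and tangent cones}

The next two statements adapt arguments of Lin \cite{L} and Tian \cite{T}. They are proved in the Appendix.

\begin{prop}\label{compactness}
Let $A_i$ be singular instantons on $U$ for structures $\Phi_i\to\Phi$ in $C^\infty_{loc}$. Suppose their energy measures converge to $\mu$, and put $\Sigma=\{\Theta_\mu\geq\epsilon_0\}$.
\begin{enumerate}
\item Each compact subset of $U\setminus\Sigma$ misses $S_i$ for large $i$. After bundle isomorphisms, a subsequence converges smoothly on such subsets to an instanton $A$. Moreover $\mu=|F_A|^2\vol+\nu$, where the defect measure $\nu$ is supported on $\Sigma$.
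\item If $\nu=0$, then $A$ is a singular instanton with singular set $\Sigma$.
\item If $\Theta_\mu<1$ on $U$, then $\nu=0$.
\end{enumerate}
\end{prop}

We write $A_i\to A$ for convergence as in this proposition with $\nu=0$. This is the meaning of ``without loss of energy''. If $x_i\to x$, monotonicity gives $\limsup\Theta_{A_i}(x_i)\leq\Theta_A(x)$.

In local coordinates, $A_{x,\rho}$ denotes the pullback of $A$ by $y\mapsto x+\rho y$, with the rescaled structure. A \emph{cone} is a singular instanton on $(\R^8,\Phi_0)$ with $R\ip F=0$, where $R$ is the Euler vector field. Its \emph{density} is $\Theta(0)$ and its \emph{spine} is $\{v:v\ip F=0\}$. A \emph{tangent cone} at $x$ is a limit of $A_{x,\rho_i}$ with $\rho_i\to0$, in coordinates with $\Phi(x)=\Phi_0$. If $\Theta(x)<1$, every sequence $\rho_i\to0$ has a subsequence that produces one.

\begin{fact}\label{strata}
On a cone, $\theta(p,\rho)\leq\Theta(0)$ for all $p$ and $\rho$, and the spine $V$ equals $\{p:\Theta(p)=\Theta(0)\}$. The energy measure and the singular set are invariant under dilations and under $V$. The spine of a tangent cone at $p$ contains $V+\R p$. For any singular instanton, the set of points of $S\cap\{\Theta<1\}$ at which all tangent cones have spine of dimension $\leq k$ has Hausdorff dimension $\leq k$.
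\end{fact}

\subsection{The Fubini--Study cylinder}

Write $\R^8=\R^2\times\C^3$ with coordinates $(t,z)$. Let $e_1,e_2$ be the standard basis of $V_0=\R^2\times\{0\}$. We call $\C^3$ the \emph{vertical} space. Let $A_0$ be the pullback to $\R^8\setminus V_0$ of the Fubini--Study connection on the traceless skew-Hermitian endomorphisms of $T\PP^2$, and let $F_0$ be its curvature. Since $|F_0|$ is a multiple of $|z|^{-2}$, a cutoff argument shows that $A_0$ satisfies (i) and (ii). It is a cone with spine $V_0$. Its images under $Spin(7)$ are the \emph{Fubini--Study cylinders}, and we call their spines \emph{axes}.

\begin{fact}\label{topology}
The bundle of $A_0$ is non-trivial on $\Sp^5\subset\C^3$.
\end{fact}

Indeed, it is associated with the $SU(2)$-bundle $SU(3)\to\Sp^5$. That bundle is non-trivial because $\pi_4(SU(3))=0$, while $\pi_4(SU(2))=\pi_4(SO(3))=\Z/2$.

\begin{lem}\label{cones}
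The Fubini--Study cylinders have density $3/4$. A non-flat cone of density less than $1$ has a spine $V$ of dimension at most $2$. If $\dim V=2$, it is the Fubini--Study cylinder with axis $V$.
\end{lem}

\begin{proof}
If $\dim V\geq3$, then $\dim V\geq4$ by Fact \ref{algebra}. Then $|F|^2$ is a locally integrable function of at most four variables, homogeneous of degree $-4$, so it vanishes.

Let $\dim V=2$. A tangent cone at a singular point outside $V$ would contradict the previous paragraph, so $S=V$. Parallel transport along $V$ and along rays identifies the cone with the pullback of a connection on $\Sp^5\subset V^\perp$. Its curvature is primitive of type $(1,1)$, so it is also annihilated by the Hopf vector field.

The holonomy group is connected. If it were abelian, $F$ would be a harmonic $2$-form on $\Sp^5$, hence zero. So the holonomy is $SO(3)$. The horizontal lift of the Hopf flow preserves the connection. Its time $2\pi$ map centralizes the holonomy, and so is the identity. Thus the connection descends to an irreducible anti-self-dual connection on $\PP^2$. This is induced by a Hermitian Yang--Mills connection on a stable rank two bundle.

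The energy on $\PP^2$ is $8\pi^2\kappa$, where $\kappa=c_2-c_1^2/4$. The energy of the cone in the unit ball of $\R^8$ is
\[
8\pi^2\kappa\int_{|t|<1}\pi(1-|t|^2)\,dt=8\pi^2\kappa\,\omega_4 ,
\]
so its density is $\kappa$. For $T\PP^2$ we get $\kappa=3/4$. In general $4\kappa\equiv0$ or $3$ modulo $4$, so $0<\kappa<1$ forces $4c_2-c_1^2=3$. A stable rank two bundle on $\PP^2$ with this discriminant is a twist of $T\PP^2$ \cite[Lemma 4.5]{W1}, and its projective Hermitian Yang--Mills connection is unique.
\end{proof}

The spine is determined by the energy measure. So if the structures converge to $\Phi_0$ and the energy measures converge to that of a Fubini--Study cylinder, a subsequence of the instantons converges to that cylinder. We use this in diagonal arguments.

\section{Atiyah classes and a Liouville theorem}\label{sec linear}

For an instanton $A$ and $u\in\Omega^1(\g)$, the gauge-fixed linearized operator is
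\[
Lu=(d_A^\star u,\ 2\pi_7d_Au).
\]
Since $|\pi_7(\xi\wedge u)|^2=\frac14|\xi\wedge u|^2$, its symbol at a unit covector is an isometry. Thus $L$ is a Dirac operator. For every vector field $X$,
\begin{equation}\label{aux}
L(X\ip F)=\Big(\langle dX^\flat,F\rangle,\ 2\pi_7\sum_le^l\wedge(\nabla_lX\ip F)\Big)+b(X,F),
\end{equation}
where $b$ is bilinear with coefficients linear in $\nabla\Phi$ (see the Appendix). In coordinates this reads
\begin{equation}\label{aux coord}
L(X\ip F)=b_1(\partial X,F)+b_0(X,F).
\end{equation}
Here $b_0,b_1$ are bilinear, their coefficients are smooth and independent of $A$, and $|b_0|\leq C|\partial\Phi|$. In particular $L(c\ip F_0)=0$ for constant $c$. Following \cite{W1}, we call these solutions Atiyah classes.

\subsection{The link operator}

Let $A=A_0$ and $r=|z|$. Write $L=\sum\sigma_l\nabla_l$ in Cartesian coordinates. The matrices $E_l=\sigma_1^\star\sigma_l$, $l\geq2$, are skew-symmetric anticommuting complex structures. Extend $E$ linearly to vectors, put $E_r=E(\partial_r)$, and let $f_a$ be an orthonormal frame of $\Sp^5$. Then
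\begin{equation}\label{polar}
\sigma_1^\star L=\partial_{t_1}+E_2\partial_{t_2}+E_r\Big(\partial_r+\frac{5}{2r}-\frac{P}{r}\Big),\qquad P=\frac52+E_r\sum_aE(f_a)\nabla_{f_a}.
\end{equation}
The operator $P$ is self-adjoint and elliptic on $\R^8\otimes\g\to\Sp^5$. It commutes with $E_2$ and anticommutes with $E_r$. If $P\varphi=b\varphi$, then $r^{b-5/2}\varphi$ is a $t$-independent solution of $Lu=0$.

The next lemma is the part we need of Wang's computations \cite{W1,W2}, with the eigenvalues shifted by $3/2$. We include a proof along his lines.

\begin{lem}\label{spectrum}
The only eigenvalues of $P$ in $[-\frac32,\frac32]$ are $\pm\frac12$. The solutions corresponding to $b=\frac12$ are exactly the forms $c\ip F_0$ with $c\in\C^3$.
\end{lem}

\begin{proof}
Let $u=r^{b-5/2}\varphi$ be such a solution and put $m=b-\frac32\in[-3,0]$. As a $1$-form, $u$ is homogeneous of degree $m$. It solves the linearized Yang--Mills equation in Coulomb gauge:
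\[
\sum_l\nabla_l\nabla_lu_j=2\sum_l[F_{lj},u_l].
\]
A harmonic section of $\g$ on $\C^3\setminus O$ which is homogeneous of degree $s\in[-4,0]$ vanishes. This is because $s(s+4)\leq0$ and $\g$ has no parallel sections on $\Sp^5$.

The components $u(e_1),u(e_2)$ are harmonic of degree $m-1$, so they vanish. By Fact \ref{algebra}, $d_Au$ is then primitive of type $(1,1)$. Let $R$ be the Euler field of $\C^3$ and $J$ the complex structure. Both $R$ and $JR$ annihilate $F_0$, and $d_A^\star u=0=\Lambda d_Au$. Hence $u(R)$ and $u(JR)$ are harmonic of degree $m$, and they vanish too.

Thus $u^{0,1}$ is horizontal and $\bar\partial$-closed. By Cartan's formula it is invariant under the antiholomorphic Euler field, so it has weight $m$ under the Hopf action. Therefore $m\in\Z$, and $u^{0,1}$ defines a class in $H^1(\PP^2,End_0T\PP^2(m))$. If this class is zero, then $u^{0,1}=\bar\partial f$ with $f$ homogeneous of degree $m$. Since $\bar\partial^\star u^{0,1}=0$ and $\Lambda F_0=0$, the section $f$ is harmonic, so $u=0$.

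For $-3\leq m\leq0$, stability and Serre duality give $h^0=h^2=0$. Riemann--Roch then gives
\[
h^1(End_0T\PP^2(m))=3-\tfrac32(m+1)(m+2).
\]
This is $0$ for $m=0,-3$, and $3$ for $m=-1,-2$. The Atiyah classes form a real $6$-dimensional space with $m=-1$, so they exhaust that eigenspace.
\end{proof}

\subsection{The Dirac system}

\begin{prop}\label{liouville}
Let $0<\delta<1$ and $0\leq\beta<1$. Suppose $Lu=0$ on $\R^8\setminus V_0$ and
\[
|u(x)|\leq Cr^{-2-\delta}(1+|x|)^\beta .
\]
Then $u=c\ip F_0$ for some $c\in\C^3$.
\end{prop}

\begin{proof}
Fix an eigenvalue $b>0$ of $P$. By Lemma \ref{spectrum}, $b\geq\frac12$ and $0$ is not an eigenvalue. Let $v_\pm(t,r)$ be the components of $r^{5/2}u$ in the eigenspaces for $\pm b$. Put $Q=E_r(\partial_{t_1}+E_2\partial_{t_2})$, so that $Q^2=-\Delta_t$, where $\Delta_t=\partial_{t_1}^2+\partial_{t_2}^2$. By \eqref{polar}, $v_-$ and $h=r^{-b}v_+$ satisfy
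\begin{equation}\label{dirac}
r^b\partial_rh=Qv_-,\qquad \partial_r(r^bv_-)=r^bQv_+ .
\end{equation}
Hence $\partial_r(r^{2b}\partial_rh)=-r^{2b}\Delta_th$. As tempered distributions in $t$, the $v_\pm$ are $O(r^{1/2-\delta})$ as $r\to0$, and they grow at most polynomially as $r\to\infty$.

Take the Fourier transform in $t$. For $\xi\neq0$, the equation $\partial_r(r^{2b}\partial_r\hat h)=r^{2b}|\xi|^2\hat h$ has the fundamental solutions
\[
p=(|\xi|r)^{\frac12-b}I_{b-\frac12}(|\xi|r),\qquad q=(|\xi|r)^{\frac12-b}K_{b-\frac12}(|\xi|r),
\]
where $I$ and $K$ are the modified Bessel functions. The Wronskians
\[
W_p=r^{2b}(p\,\partial_r\hat h-\hat h\,\partial_rp),\qquad W_q=r^{2b}(q\,\partial_r\hat h-\hat h\,\partial_rq)
\]
are distributions on $\{\xi\neq0\}$ that do not depend on $r$.

By \eqref{dirac}, $W_p=r^b(p\,\widehat{Qv_-}-\hat v_+\partial_rp)$. This tends to $0$ as $r\to0$, because $p$ is smooth up to $r=0$ and $b+\frac12-\delta>0$. As $r\to\infty$, the function $q$ and its derivatives decay exponentially, locally uniformly in $\xi\neq0$. So $W_q$ vanishes as well. It follows that $\hat h$ is supported at $\xi=0$.

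Thus $v_+$ is a polynomial in $t$. Since $\beta<1$, it is independent of $t$. Now \eqref{dirac} shows that $r^bv_-$ is independent of $r$, so it vanishes. Then $v_+=r^b\varphi$ with $\varphi$ constant. If $\varphi\neq0$, the growth bound gives $b\leq\frac12-\delta+\beta<\frac32$. Lemma \ref{spectrum} finishes the proof.
\end{proof}

\section{The singular set has no gaps}\label{sec gaps}

\begin{Terminology}\label{convention}
A \emph{model sequence} is a sequence of singular instantons $A_i$, defined on balls exhausting $\R^8$, such that $\Phi_i\to\Phi_0$ and $A_i$ converges to a Fubini--Study cylinder. We write $r$ for the Euclidean distance to $S_i$, and we often omit the index $i$.

An estimate for a model sequence is understood to hold \emph{on each compact set, for all sufficiently large $i$, with a constant independent of $i$}. How large $i$ must be may depend on the estimate. For example, $\Theta_{A_i}<1$ in this sense, by upper semicontinuity.
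\end{Terminology}

\begin{lem}\label{no gap}
Let $A_i$ be a model sequence, with limit $A_0$ say. Fix $p\in V_0$ and $s>0$. For large $i$, the disc $\{t\}\times B^6_s$ meets $S_i$ whenever $|t-p|\leq s$, and one of these discs contains a point of density $3/4$. In particular $S_i\to V_0$ locally in the Hausdorff sense.
\end{lem}

\begin{proof}
For large $i$, the bundle of $A_i$ on each sphere $\{t\}\times\partial B^6_s$ is isomorphic to that of $A_0$. By Fact \ref{topology} it does not extend over the disc, so the disc meets $S_i$.

The part of $S_i$ lying in these discs projects onto a $2$-disc, so it has dimension at least $2$. By Fact \ref{strata}, one of its points has a tangent cone with spine of dimension at least $2$. Lemma \ref{cones} shows that this point has density $3/4$.
\end{proof}

\begin{prop}\label{all scales}
Let $A_i$ be a model sequence. If the points $x_i\in S_i$ are bounded and $\rho_i\to0$, then a subsequence of $(A_i)_{x_i,\rho_i}$ is again a model sequence. Moreover
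\begin{equation}\label{curv}
|\nabla^mF|\leq C_mr^{-2-m}\qquad(m\geq0).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal K$ be the set of energy measures of cones of density $3/4$, with a metric inducing weak convergence. It is compact by Proposition \ref{compactness}. Let $\mathcal K_{FS}\subset\mathcal K$ be the compact subset coming from the Fubini--Study cylinders.

\emph{Step 1: $\mathcal K_{FS}$ is open in $\mathcal K$.} Suppose cones of density $3/4$ converge to a Fubini--Study cylinder. By Lemma \ref{no gap}, they eventually have points of density $3/4$ near two linearly independent points of the axis. These points lie in their spines, so Lemma \ref{cones} applies. Consequently $\mathcal K_{FS}$ has positive distance from $\mathcal K\setminus\mathcal K_{FS}$.

\emph{Step 2: points of high density.} Let $S_i^*$ be the closed set $\{\Theta_{A_i}\geq3/4\}$, and suppose first that $x_i\in S_i^*$. We have $\limsup\theta_{A_i}(x_i,1)\leq3/4$. By monotonicity, $\theta_{A_i}(x_i,\sigma_i)\to3/4$ for every sequence $\sigma_i\to0$. So the rescalings $(A_i)_{x_i,\sigma_i}$ subconverge to a cone of density $3/4$.

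The points $x_i$ approach the axis. Hence we can choose $s_i\geq\rho_i$, tending to $0$ so slowly that the energy measures of $(A_i)_{x_i,s_i}$ approach $\mathcal K_{FS}$. As $\sigma$ decreases from $s_i$ to $\rho_i$, the energy measure of $(A_i)_{x_i,\sigma}$ moves continuously. It stays within $o(1)$ of $\mathcal K$, so by Step 1 it stays within $o(1)$ of $\mathcal K_{FS}$. This proves the first assertion for $x_i\in S_i^*$.

\emph{Step 3: $S_i=S_i^*$ on compact sets.} Suppose there is a bounded sequence $y_i\in S_i\setminus S_i^*$. Let $x_i$ be a nearest point of $S_i^*$. By Lemma \ref{no gap}, $\rho_i=|y_i-x_i|\to0$. Rescale at $(x_i,\rho_i)$ and use Step 2. By Lemma \ref{no gap} again, the rescaled sets $S_i^*$ converge to the axis of the limit. So the rescaled points $y_i$ subconverge to a point at distance $1$ from that axis. This is impossible for singular points, and the first assertion follows.

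If \eqref{curv} failed at bounded points $y_i$, smooth convergence off the axis would force $r(y_i)\to0$. Rescale by $r(y_i)$ at a nearest singular point. The first assertion and smooth convergence then give a contradiction.
\end{proof}

\section{Jacobi fields along the singular set}\label{sec expansion}

We repeatedly pass to limits in the following way. Along a model sequence, suppose $u_i$ is locally bounded off the axis and $Lu_i\to0$ locally uniformly there. By interior $W^{1,p}$ estimates, a subsequence converges locally uniformly off the axis to a solution of $Lu=0$ on the cylinder.

The first lemma prevents concentration near $S_i$.

\begin{lem}\label{nonconc}
Let $0<\delta<1$ and let $A_i$ be a model sequence. Suppose the forms $u_i$ are smooth on $B_1\setminus S_i$ and satisfy
\[
|u_i|\leq r^{-2-\delta},\qquad |Lu_i|\leq r^{-3},\qquad \sup r^{2+\delta/2}|u_i|<\infty .
\]
Then $\limsup_{i}\sup_{B_{1/2}}r^{2+\delta/2}|u_i|<\infty$.
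\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(B_1)$ be a cutoff function equal to $1$ on $B_{1/2}$. Then $|L(\chi u_i)|\leq Cr^{-3}$. Suppose that $M_i=\sup r^{2+\delta/2}|\chi u_i|\to\infty$ along a subsequence. Choose $y_i$ at which half of this supremum is attained. Put $\rho_i=r(y_i)$ and let $x_i\in S_i$ be a nearest point. Since $M_i\leq2\rho_i^{-\delta/2}$, we have $\rho_i\to0$.

Consider the forms with components $M_i^{-1}\rho_i^{2+\delta/2}(\chi u_i)(x_i+\rho_iy)$. They are bounded by $r^{-2-\delta/2}$, and their images under $L$ are bounded by $CM_i^{-1}\rho_i^{\delta/2}r^{-3}$. By Proposition \ref{all scales}, they subconverge to a non-zero solution $u$ on a cylinder with $|u|\leq r^{-2-\delta/2}$. Proposition \ref{liouville} says that $u$ is homogeneous of degree $-2$. The bound at infinity then forces $u=0$, a contradiction.
\end{proof}

\begin{prop}\label{expansion}
Let $0<\alpha<1$, and put $\delta=(1-\alpha)/2$ and $\beta=\alpha+\delta$. Let $A_i$ be a model sequence and $K$ a compact set. There is $C$ such that the following holds for large $i$ and every $x\in S_i\cap K$. If $w$ is smooth on $B_1(x)\setminus S_i$ and
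\[
|w|\leq r^{-2-\delta/2},\qquad |Lw|\leq r^{-3+\alpha},
\]
then there is $c\in\R^8$ with $|c|\leq C$ such that
\begin{equation}\label{expansion eq}
|w-c\ip F|(y)\leq C|y-x|^\beta\,r(y)^{-2-\delta}\qquad\text{on }B_1(x).
\end{equation}
\end{prop}

\begin{proof}
There is a universal $C_1$ such that, for vertical $c$, the bound $|c\ip F_0|\leq r^{-2-\delta}$ on $B_1$ implies $|c|\leq C_1$. Put $\rho_k=2^{-k}$. Given an integer $N$, put $M=2^{N\beta}$. We look for vectors $c_k\in\R^8$ with
\begin{equation}\label{iteration}
|w-c_k\ip F|\leq M\rho_k^\beta r^{-2-\delta}\ \text{ on }B_{\rho_k}(x),\qquad |c_k-c_{k-1}|\leq2C_1M\rho_k^\alpha .
\end{equation}
For $k\leq N$ take $c_k=0$. We claim that, if $N$ is large enough and $i\geq N$, any finite sequence satisfying \eqref{iteration} can be continued. Then $c=\lim c_k$ satisfies \eqref{expansion eq}. Indeed $|c-c_k|\leq CM\rho_k^\alpha$, while $|F|\leq Cr^{-2}$ and $r\leq\rho_k$ on $B_{\rho_k}(x)$.

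Suppose the claim fails. For each $N$ we then have $i\geq N$, $x$, $w$, and vectors $c_0,\dots,c_k$ with $k\geq N$ which cannot be continued. Rescale at $(x,\rho_k)$ and put
\[
u_N(y)=M^{-1}\rho_k^{2-\alpha}(w-c_k\ip F)(x+\rho_ky).
\]
By Proposition \ref{all scales}, we may assume that the rescaled instantons form a model sequence. From now on $r$, $F$ and $L$ refer to it.

By \eqref{iteration}, $|u_N|\leq r^{-2-\delta}$ on $B_1$. For $0\leq l\leq k$, comparison of $c_k$ with $c_{k-l}$ gives
\[
|u_N|\leq2^{l\beta}r^{-2-\delta}+C2^{l\alpha}r^{-2}\leq C2^{l\beta}r^{-2-\delta}\quad\text{on }B_{2^l}.
\]
Since $|c_k|\leq CM$, formula \eqref{aux coord} gives
\[
|Lu_N|\leq M^{-1}r^{-3+\alpha}+C\rho_k^{1-\alpha}r^{-2},
\]
and both coefficients tend to $0$. By Proposition \ref{liouville}, a subsequence of $u_N$ converges off the axis to the Atiyah class of a vector $c'$ normal to the axis. We have $|c'|\leq C_1$.

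Lemma \ref{nonconc} and \eqref{curv} give $|u_N-c'\ip F|\leq Cr^{-2-\delta/2}$ on $B_{1/2}$. Together with the convergence off the axis, this yields
\[
\sup_{B_{1/2}}r^{2+\delta}|u_N-c'\ip F|\to0 .
\]
So, for large $N$, the vector $c_{k+1}=c_k+M\rho_k^\alpha c'$ satisfies \eqref{iteration}. This is a contradiction.
\end{proof}

\section{Smoothness of the singular set}\label{sec smooth}

Throughout this section $A_i$ is a model sequence with limit $A_0$, and Terminology \ref{convention} is in force. We prove the following $\epsilon$-regularity theorem.

\begin{prop}\label{regularity}
On each compact set and for large $i$, the set $S_i$ is the graph of a function $z=\gamma_i(t)$. At each of its points the only tangent cone is the Fubini--Study cylinder whose axis is the tangent plane of the graph. For each $k$, the function $\gamma_i$ is $C^k$ for large $i$, and $\gamma_i\to0$ in $C^k$.
\end{prop}

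\subsection{Tangent planes}

Fix $\alpha\in(0,1)$ and take $\delta,\beta$ as in Proposition \ref{expansion}. For $j=1,2$ let $w_j=e_j\ip F$. By \eqref{curv} and \eqref{aux coord},
\[
\sup r^{2+\delta/2}|w_j|\to0,\qquad \sup r^{3-\alpha}|Lw_j|\to0\qquad(i\to\infty).
\]
For the first limit we also use that $w_j\to0$ off the axis. So Proposition \ref{expansion} applies to $w_j$ with an extra factor $o(1)$. After taking linear combinations, we obtain for each $x\in S_i$ vertical vectors $p_j(x)=o(1)$ with
\begin{equation}\label{tangent}
\big|(e_j+p_j(x))\ip F\big|(y)\leq o(1)\,|y-x|^\beta r(y)^{-2-\delta}\quad\text{on }B_1(x).
\end{equation}

Fix a large $i$. Since $\beta>\delta$, every tangent cone of $A_i$ at $x$ contains both vectors $e_j+p_j(x)$ in its spine. By Lemma \ref{cones}, it is the Fubini--Study cylinder whose axis $V_x$ is their span. In particular $p_j$ does not depend on $\alpha$.

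Apply \eqref{tangent} with $x$ a nearest point to $y$. This gives $|e_j\ip F|\leq o(1)r^{-2}$. Hence every limit in Proposition \ref{all scales} has axis $V_0$.

It follows that, for each $\eta>0$ and large $i$, any two points $(t,z),(t',z')\in S_i$ satisfy $|z-z'|\leq\eta|t-t'|$. Otherwise their distance would tend to $0$, and rescaling by it would produce a point of the axis outside $V_0$. Together with Lemma \ref{no gap}, this shows that $S_i$ is a graph $z=\gamma(t)$ with $\mathrm{Lip}(\gamma)\to0$.

For fixed $i$, the rescalings of $S_i$ at $x=(t,\gamma(t))$ accumulate only on $V_x$. So $\gamma$ is differentiable, and $\partial_j\gamma(t)=p_j(x)$.

\subsection{The coefficient of a Jacobi field}

Let $\nabla$ now denote the connection $A$ acting on Cartesian components. We write
\[
u\in\cO^s\quad\text{if}\quad|\nabla^mu|\leq C_mr^{s-m}\ \text{ for all }m,\qquad\qquad \cO^{s-}=\bigcap_{\epsilon>0}\cO^{s-\epsilon}.
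\]
Exponents add under products, and $F\in\cO^{-2}$. Interpolation on balls of radius $r/2$ gives
\begin{equation}\label{interp}
u\in\cO^{-2-}\ \text{ and }\ |u|\leq C_\alpha r^{-2+\alpha}\ \text{ for all }\alpha<1\quad\Longrightarrow\quad u\in\cO^{-1-}.
\end{equation}

Fix $\varrho\in C_c^\infty(B_1^2)$ with integral $1$. For a function $f$ on $\R^2$, put $f^\sharp(t,s)=\int f(t+s\tau)\varrho(\tau)\,d\tau$. If $f\in C^{0,\alpha}$ with $0<\alpha\leq1$, then
\begin{equation}\label{mollify}
|f^\sharp-f|\leq C[f]_\alpha s^\alpha,\qquad |\partial^m_{t,s}f^\sharp|\leq C_m[f]_\alpha s^{\alpha-m}\quad(m\geq1).
\end{equation}
Define
\[
\Psi(t,y)=\big(t,\ y+\gamma^\sharp(t,|y|)\big),\qquad y\in\C^3 .
\]
Since $\mathrm{Lip}(\gamma)\to0$, this is a bi-Lipschitz homeomorphism taking $V_0$ to $S_i$. It is a diffeomorphism off $V_0$, and $s=|y|$ is comparable to $r\circ\Psi$. The $m$-th derivatives of $\Psi$ and $\Psi^{-1}$ are $O(r^{1-m})$ for $m\geq1$. So $\Psi$ preserves the classes $\cO^s$ of functions.

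Define a symmetric bilinear form on the vertical space by
\[
G(t,s)(c,c')=s^4\int_{\Sp^5}\langle c\ip F,\ c'\ip F\rangle\big(\Psi(t,s\zeta)\big)\,d\zeta .
\]
Then
\begin{equation}\label{gram}
C^{-1}\leq G(t,s)\leq C\qquad\text{for all sufficiently small }s.
\end{equation}
Indeed, if $i\to\infty$ and $s_i\to0$, Proposition \ref{all scales} shows that $G(t_i,s_i)$ subconverges to the corresponding form of $A_0$. That form is positive definite.

\begin{lem}\label{coefficient}
Suppose $W\in\cO^{-2-}$ and $LW\in\cO^{-2-}$. There is a unique vertical vector valued function $c(t)$ such that, for every $\alpha<1$,
\[
|W-c(t)\ip F|\leq Cr^{-2+\alpha}\quad\text{at the points }(t,z)\text{ near }S_i .
\]
It is bounded in $C^{0,\alpha}$ for every $\alpha<1$.
\end{lem}

\begin{proof}
Apply Proposition \ref{expansion} at $x=(t,\gamma(t))$. By \eqref{tangent}, we may subtract a vector of $V_x$ to make $c=c(t)$ vertical, and \eqref{expansion eq} remains valid. On the vertical slice through $x$, the distance to $x$ is comparable to $r$. This gives the stated estimate. Uniqueness, and hence independence of $\alpha$, follow from \eqref{gram}.

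Let $s=|t-t'|$ be small. On $\Psi(\{t\}\times s\Sp^5)$, the estimates \eqref{expansion eq} at $t$ and at $t'$ give $|(c(t)-c(t'))\ip F|\leq Cs^{-2+\alpha}$. By \eqref{gram}, $|c(t)-c(t')|\leq Cs^\alpha$.
\end{proof}

\subsection{Tangential derivatives}

Consider the commuting vector fields
\[
X_j=\Psi_\star\partial_{t_j}=e_j+Y_j,\qquad Y_j=(\partial_j\gamma^\sharp)\circ\Psi^{-1},\qquad j=1,2,
\]
and put $a_j=X_j\ip F$. For a word $I$ in the letters $1,2$, let $X^I$ and $\nabla_X^I$ be the corresponding iterated derivatives. We prove the following by induction on $k\geq1$.

\medskip
\noindent$(H_k)$\quad \emph{The function $\gamma$ is bounded in $C^{k,\alpha}$ for every $\alpha<1$, and $\nabla_X^Ia_j\in\cO^{-1-}$ for $|I|\leq k-1$.}

\medskip
\noindent This will complete the proof of Proposition \ref{regularity}, since $\gamma_i\to0$ uniformly.

For $k=1$, apply Lemma \ref{coefficient} to $e_j\ip F$. By \eqref{tangent} its coefficient is $-\partial_j\gamma$, so $\gamma$ is bounded in $C^{1,\alpha}$. By \eqref{mollify}, $Y_j-\partial_j\gamma(t)=O(r^\alpha)$. Thus $a_j=O(r^{-2+\alpha})$, and \eqref{interp} gives $(H_1)$. Now assume $(H_k)$.

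\medskip
\noindent\textbf{Step 1: the lower order terms.} We have $X^IY_j=(\partial^I\partial_j\gamma^\sharp)\circ\Psi^{-1}$. By \eqref{mollify},
\[
X^IY_j\in\cO^{0-}\quad(|I|\leq k),\qquad\qquad \partial X^IY_j\in\cO^{0-}\quad(|I|\leq k-1).
\]
Since $[X_j,\partial_l]=-(\partial_lY_j^m)\partial_m$, the difference $X^I\partial Y_j-\partial X^IY_j$ is a polynomial in the quantities $\partial X^{J}Y$ with $|J|<|I|$. Hence
\begin{equation}\label{Y}
X^I\partial Y_j\in\cO^{0-}\quad(|I|\leq k-1),\qquad X^I\partial Y_j-\partial X^IY_j\in\cO^{0-}\quad(|I|=k).
\end{equation}
Also $X^If\in\cO^{0-}$ for $|I|\leq k$, whenever $f$ is one of the smooth coefficients of $L$, $b_0$ or $b_1$.

On sections of $\g$ we have
\[
[\nabla_{X_j},\nabla_l]=-(\partial_lY_j^m)\nabla_m+\mathrm{ad}\big(a_j(e_l)\big).
\]
In $[\nabla_X^I,\nabla_l]a_j$ one factor $\nabla_X$ is used up by this commutator. By the Leibniz rule, each resulting term is of one of two types. The first is a bracket of two factors $\nabla_X^Ja$ with $|J|<|I|$. The second is a factor $X^J\partial Y$ with $|J|<|I|$, multiplied by $a_j$ differentiated once by some $\nabla_m$ and fewer than $|I|$ times by $\nabla_X$. Induction on $|I|$, using $(H_k)$ and \eqref{Y}, now gives
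\begin{equation}\label{comm}
[\nabla_X^I,\nabla_l]a_j\in\cO^{-2-}\quad(|I|\leq k),\qquad \nabla_X^I\nabla_la_j\in\cO^{-2-}\quad(|I|\leq k-1).
\end{equation}
The Bianchi identity gives $\nabla_{X_j}F=d_Aa_j-\sum_ldx^l\wedge(\partial_lY_j\ip F)$. Another induction yields
\begin{equation}\label{XF}
\nabla_X^IF\in\cO^{-2-}\qquad(|I|\leq k).
\end{equation}

\noindent\textbf{Step 2: an approximate Jacobi field.} Fix $I$ with $|I|=k$, and put
\[
W=\nabla_X^Ia_j-(X^IY_j)\ip F .
\]
Both terms lie in $\cO^{-2-}$. Modulo $\cO^{-2-}$, formulas \eqref{comm}, \eqref{aux coord}, \eqref{XF} and \eqref{Y} give
\begin{align*}
L\nabla_X^Ia_j&\equiv\nabla_X^ILa_j=\nabla_X^I\big(b_1(\partial Y_j,F)+b_0(X_j,F)\big)\\
&\equiv b_1(X^I\partial Y_j,F)\equiv b_1(\partial X^IY_j,F)\equiv L\big((X^IY_j)\ip F\big).
\end{align*}
So $LW\in\cO^{-2-}$. By Lemma \ref{coefficient} there is a function $c(t)$, bounded in every $C^{0,\alpha}$ with $\alpha<1$, such that
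\begin{equation}\label{top}
\nabla_X^Ia_j=Z\ip F+O(r^{-2+\alpha}),\qquad Z(t,s)=\partial^I\partial_j\gamma^\sharp(t,s)+c(t).
\end{equation}

\noindent\textbf{Step 3: identification of $c$.} Write $\nabla_X^Ia_j=\nabla_{X_l}u$, where $u\in\cO^{-1-}$ by $(H_k)$. Define a vertical vector $q(t,s)$ by
\[
\langle q(t,s),c'\rangle=s^4\int_{\Sp^5}\langle u,\ c'\ip F\rangle\big(\Psi(t,s\zeta)\big)\,d\zeta .
\]
Differentiation in $t_l$ acts on the integrand as $\nabla_{X_l}$. By \eqref{XF} and \eqref{top}, for small $\epsilon>0$,
\[
q=O(s^{1-\epsilon}),\qquad \partial_{t_l}G=O(s^{-\epsilon}),\qquad \partial_{t_l}q=GZ+O(s^\alpha+s^{1-2\epsilon}).
\]
By \eqref{gram}, it follows that
\[
Z=\partial_{t_l}(G^{-1}q)+O(s^\alpha+s^{1-2\epsilon}).
\]
As $s\to0$, $G^{-1}q\to0$ uniformly. Therefore $Z(\cdot,s)\to0$ as a distribution in $t$. On the other hand, $Z(\cdot,s)\to\partial^I\partial_j\gamma+c$ as a distribution. Hence $\partial^I\partial_j\gamma=-c$, and $\gamma$ is bounded in $C^{k+1,\alpha}$.

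Finally $Z=c-c^\sharp=O(s^\alpha)$. By \eqref{top} and \eqref{interp}, $\nabla_X^Ia_j\in\cO^{-1-}$. This proves $(H_{k+1})$, and with it Proposition \ref{regularity}. \qed

\subsection{The rate of convergence}

By Lemma \ref{spectrum} and discreteness of the spectrum, we can fix $\alpha_0\in(0,1)$ such that $P$ has no eigenvalue in $[\frac32,\frac32+\alpha_0]$. Let $R$ be half the gradient of the squared Riemannian distance to $S_i$. By Proposition \ref{regularity}, $R$ is bounded in $C^2$.

\begin{lem}\label{rate}
$|R\ip F|\leq Cr^{-1+\alpha_0}$.
\end{lem}

\begin{proof}
Fix $0<\epsilon<1-\alpha_0$. Up to $O(r)$, the endomorphism $\nabla R$ is the identity minus the projection to $TS_i$. The identity contributes nothing to \eqref{aux}, because $\sum e^l\wedge(e_l\ip F)=2F$ and $\pi_7F=0$. The projection contributes $O(r^{-1-\epsilon})$, because $a_j\in\cO^{-1-}$ and the $X_j$ span $TS_i$ up to $O(r)$. Also $dR^\flat=0$ and $X_jR=O(r)$. Let $\chi$ be a compactly supported cutoff function and put $u=\chi\,R\ip F$. Using \eqref{XF}, we obtain
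\[
|u|\leq Cr^{-1},\qquad |Lu|+|\nabla_{X_j}u|\leq Cr^{-1-\epsilon}.
\]

For $\sigma>0$, the number $M=\sup|u|/(r^{-1+\alpha_0}+\sigma r^{-1})$ is finite. It suffices to bound it independently of $\sigma$ and of large $i$. Suppose $M_i\to\infty$ along a sequence, and choose $y_i$ at which half of the supremum is attained. Then $\rho_i=r(y_i)\to0$. Rescale by $\rho_i$ at a nearest singular point, and divide $u$ by $M_i(\rho_i^{-1+\alpha_0}+\sigma_i\rho_i^{-1})$.

The resulting forms are bounded by $r^{-1+\alpha_0}+r^{-1}$. Their images under $L$ and $\nabla_{X_j}$ are $O(M_i^{-1}\rho_i^{1-\alpha_0-\epsilon}r^{-1-\epsilon})$, and $X_j\to e_j$ uniformly. So they subconverge to a non-zero $t$-independent solution on $A_0$ with the same bound. Its component in an eigenspace of $P$ has the form $r^{b-5/2}\varphi$. The bound forces $\varphi=0$ unless $b\in[\frac32,\frac32+\alpha_0]$. This contradicts the choice of $\alpha_0$.
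\end{proof}

\section{Proof of Theorems A, B, C and Corollary D}\label{sec proofs}

\begin{proof}[\textbf{Proof of Theorem A}]
We may take $n=8$, since $S$ is a smooth curve if $S\times\R$ is a smooth surface. In suitable coordinates, some sequence $A_{x,\rho_i}$ is a model sequence with limit $A_0$. By Proposition \ref{regularity}, $S$ is a $C^1$ surface near $x$ and assertion 2 holds there. In particular, all nearby singular points are FS points. Applying the proposition at each of them, and for each $k$, shows that $S$ is smooth.

The curvature estimates follow from \eqref{curv}, $(H_1)$ and Lemma \ref{rate}. Here we use that $T$ is a bounded combination of the $X_j$ up to $O(r)$. The bound on $|F|$ and interior estimates give $|\nabla^mF|=O(r^{-2-m})$ for all $m$ near $x$. By interpolation, $\partial_r\ip F\in\cO^{-2+\alpha}$ for any $\alpha<\alpha_0$.

On a normal disc choose a radial gauge, and regard $A$ as a path of connections $A(r)$ on $\Sp^5$. Its velocity is the restriction of $\partial_r\ip F$, which is $O(r^{\alpha-1})$ in every $C^m(\Sp^5)$. So $A(r)$ converges at rate $r^\alpha$ in every $C^m$. By assertion 2, the limit is the Fubini--Study connection.
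\end{proof}

\begin{proof}[\textbf{Proof of Theorem C}]
Again take $n=8$. Let $x$ be an FS point of $A$. Choose coordinates with $\Phi(x)=\Phi_0$ and $T_xS=V_0$, and fix $k$. We claim there is $\rho>0$ with the following property. For all large $i$, the singular set of $(A_i)_{x,\rho}$ in $B^2_1\times B^6_1$ is a graph over $B_1^2$, has $C^k$ norm at most $1$, and consists of FS points.

If not, there are $\rho_l\to0$ and, for each $l$, arbitrarily large indices for which this fails. Choose these indices $i_l$ large enough. Then a subsequence of $(A_{i_l})_{x,\rho_l}$ is a model sequence with limit $A_0$. This contradicts Proposition \ref{regularity}.

The sets $S_i$ accumulate only on $S$, so the graphs converge uniformly near $x$, and hence in $C^{k-1}$. Since $k$ and $x$ are arbitrary, the convergence is smooth on compact subsets of the set of FS points.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
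For $n=8$, Lemma \ref{cones} and Fact \ref{strata} show that the points of $S\cap U$ which are not FS points form a set of dimension at most $1$. By Theorem A, this set is relatively closed and its complement in $S\cap U$ is a smooth surface.

Let $n=7$ and $x\in S\cap U$. Let $\mathcal C$ be a tangent cone at $x$, and let $p\neq0$ be a singular point of $\mathcal C$. A tangent cone of $\mathcal C$ at $p$ is invariant in the direction of $p$ and has density less than $1$. By Lemma \ref{cones}, applied after taking the product with $\R$, the point $p$ is an FS point. By Theorem A and dilation invariance, the singular set of $\mathcal C$ away from the origin is a finite union of rays.

We claim there is $\rho_0>0$ such that each $y\in S$ with $0<|y-x|<\rho_0$ is an FS point, and $T_yS$ makes an angle less than $\pi/4$ with $y-x$. Otherwise take counterexamples $y_i\to x$ and rescale by $|y_i-x|$. A subsequence converges to a tangent cone, and the rescaled points $y_i$ converge to a point on one of its singular rays. This contradicts Theorem C.

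Thus $y\mapsto|y-x|$ is a proper local diffeomorphism from $S\cap\{0<|y-x|<\rho_0\}$ to $(0,\rho_0)$. Its domain therefore consists of $N<\infty$ disjoint arcs. Each ends at $x$ and has length at most $\sqrt2\rho_0$.

Suppose $N>0$. From a small $6$-sphere around $x$, remove small open discs around its $N$ singular points. The bundle is defined on the remainder, which is simply connected. Its classifying map induces a homomorphism from $\pi_5$ of the remainder to $\pi_5(BSO(3))=\Z/2$. The $N$ boundary spheres, suitably oriented, sum to zero. By Fact \ref{topology}, each of them maps to the generator. So $N$ is even.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary D}]
Off the support of the defect measure, the limit is a singular instanton and the convergence is without loss of energy (Proposition \ref{compactness}). By Theorem C, an FS point there would force the approximating instantons to be singular.

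Near a point where the limit measure has density less than $1$, the defect measure vanishes, again by Proposition \ref{compactness}. If $n=7$, Theorem B applies there, and no arcs can occur.
\end{proof}

\section{Appendix}

\subsection{Monotonicity and the proof of Fact \ref{strata}}

Let $A$ satisfy (i) and (ii) of Definition \ref{def singular}, and let $X$ be a compactly supported vector field. Keep $A$ fixed and pull back $\Phi$ by the flow of $X$. The right side of \eqref{calibration} vanishes to second order. So the first variation of the energy equals $\int\mathcal L_X\Phi\wedge\tr(F\wedge F)$. By Cartan's formula and (ii),
\begin{equation}\label{stationary}
\int|F|^2\,\mathrm{div}X-2\sum_{k,l}\langle\nabla_kX,e_l\rangle\langle e_k\ip F,e_l\ip F\rangle=\int(X\ip d\Phi)\wedge\tr(F\wedge F).
\end{equation}
Radial vector fields give Price's formula \cite{P} in the usual way. If $\ell$ is the distance to $x$ and $\sigma<\rho$ are small, then
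\begin{equation}\label{monotone}
e^{C\rho}\theta(x,\rho)-e^{C\sigma}\theta(x,\sigma)\geq c\int_{B_\rho(x)\setminus B_\sigma(x)}\ell^{-4}|\partial_\ell\ip F|^2 .
\end{equation}
Here $c>0$ is universal, and $C\to0$ as $\Phi\to\Phi_0$ smoothly.

Monotonicity passes to any limit $\mu$ of energy measures. A tangent measure of $\mu$ is itself the limit of the energy measures of instantons $A_i'$ whose structures tend to $\Phi_0$. For this measure $\theta(0,\cdot)$ is constant, and $\theta(p,\rho)$ increases to $\Theta(0)$ as $\rho\to\infty$. By \eqref{monotone}, $R\ip F_{A'_i}\to0$ in $L^2_{loc}$. If $\Theta(p)=\Theta(0)$, then also $(R-p)\ip F_{A'_i}\to0$, and therefore
\begin{equation}\label{split}
p\ip F_{A'_i}\to0\quad\text{in }L^2_{loc}.
\end{equation}
Inserting $X=fR$ and $X=fp$ in \eqref{stationary} shows that the tangent measure is conical and invariant under translations along $p$. Hence $\{\Theta=\Theta(0)\}$ is a linear subspace, which we call the spine of the measure.

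The stratification theorem \cite{Wh} now applies. It says that the points of positive density at which every tangent measure has spine of dimension $\leq k$ form a set of dimension $\leq k$. The same computations applied to a single cone give the other statements of Fact \ref{strata}.

\subsection{Proof of Proposition \ref{compactness}}

If $\Theta_\mu(x)<\epsilon_0$, monotonicity gives $\Theta_{A_i}<\epsilon_0$ on a fixed ball around $x$ for large $i$. By (iii), this ball misses $S_i$. The $\epsilon$-regularity theorem and Uhlenbeck's gauge fixing then give assertion 1. The set $\Sigma$ has locally finite $\mathcal H^4$ measure, and $\nu\leq C\,\mathcal H^4|_\Sigma$ locally. If $\nu=0$, the Chern--Weil currents converge, which gives assertion 2.

Suppose that $\Theta_\mu<1$ and $\nu\neq0$. Then $\mathcal H^4(\Sigma)>0$. By stratification, some tangent measure at a point of $\Sigma$ is invariant along a $4$-plane $\Pi$. Being conical, it equals $8\pi^2\vartheta\,\mathcal H^4|_\Pi$, where $0<\vartheta<1$. Let $A_i'$ be a sequence converging to it as above.

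If $\Pi$ is not Cayley, Fact \ref{algebra} bounds $|F_{A'_i}|$ by the contractions of $F_{A'_i}$ with $\Pi$. Then \eqref{split} gives $\vartheta=0$, which is false. So $\Pi$ is Cayley.

Let $\chi\in C_c^\infty(\Pi^\perp)$ be a radial cutoff function equal to $1$ near the origin. For $p$ in the unit ball of $\Pi$, put
\[
f_i(p)=\int_{p+\Pi^\perp}\chi\,\tr(F_{A'_i}\wedge F_{A'_i}).
\]
The singular set of $A_i'$ is $\mathcal H^4$-null, so almost every slice misses it. Off $\Pi$, the curvature tends to zero locally uniformly. By Chern--Weil theory on a $4$-disc with almost flat boundary, $f_i\in8\pi^2\Z+o(1)$ almost everywhere, uniformly in $p$.

By (ii), the distributional differential of $f_i$ is an integral over the support of $d\chi$. So it tends to zero uniformly. Thus $f_i=8\pi^2k_i+o(1)$ with $k_i\in\Z$ independent of $p$. By \eqref{calibration} and \eqref{split}, the integral of $\chi|F_{A'_i}|^2$ over $\{|p|<1\}\times\Pi^\perp$ is $\pm\int f_i+o(1)$. Hence $\vartheta\in\Z$, a contradiction. \qed

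\subsection{Proof of formula \eqref{aux}}

The Leibniz rule and the Bianchi identity give
\[
d_A^\star(X\ip F)=\langle dX^\flat,F\rangle-X\ip d_A^\star F,\qquad d_A(X\ip F)=\nabla_XF+\sum_le^l\wedge(\nabla_lX\ip F).
\]
Differentiating the instanton equation gives $d_A^\star F=\pm\star(d\Phi\wedge F)$ and $\pi_7\nabla_XF=-(\nabla_X\pi_7)F$. Substituting these proves \eqref{aux}. \qed

\end{document}
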